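\documentclass[10pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}\newcommand{\LL}{\mathbb L}
\newcommand{\M}{\mathcal M}\newcommand{\cL}{\mathcal L}\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}\newcommand{\cK}{\mathcal K}\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cE}{\mathcal E}
\newcommand{\Zed}{\mathfrak Z}\newcommand{\fP}{\mathfrak P}\newcommand{\ball}{\mathfrak D}
\newcommand{\hdeg}{\widehat{\deg}\,}\newcommand{\hch}{\widehat{\mathrm{ch}}}
\newcommand{\hCH}{\widehat{\mathrm{CH}}}\newcommand{\hc}{\widehat c}
\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Fil}{Fil}
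\DeclareMathOperator{\trd}{trd}\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\Ei}{Ei}
\DeclareMathOperator{\Spec}{Spec}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Improper special cycles on ball quotients of the second kind and Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an arithmetic Siegel--Weil formula, in every dimension and for every Fourier coefficient, for the compact ball quotients attached to a division algebra with an involution of the second kind over an imaginary quadratic field. These varieties have no special divisors. Their integral models nevertheless carry special cycles of virtual dimension zero, which lie in positive characteristic and are usually improper. We identify the generating series of their arithmetic degrees with the central derivative of an Eisenstein series on an inner form of $U(n,n)$, up to logarithms of a fixed finite set of primes. The constant term is an arithmetic volume. We compute exactly the contribution to it of the primes at which the algebra remains a division algebra, among them the primes of uniformization by Drinfeld's upper half-space.
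\end{abstract}
\maketitle

\section{Introduction}
To a Hermitian matrix $T$ of size $n$, Kudla and Rapoport \cite{KR} attach a cycle on an integral model of a unitary Shimura variety of signature $(n-1,1)$. Kudla's programme \cite{Ku} predicts that the arithmetic degrees of these cycles are the Fourier coefficients of the central derivative of an Eisenstein series. Each cycle is part of an intersection of $n$ special divisors, and this intersection is rarely proper. Sankaran \cite{San} confirmed the prediction for the improper intersections that occur when $n=2$ at primes uniformized by Drinfeld's half-plane.

For non-singular $T$ and arbitrary $n$, the underlying local identities are now theorems of Liu \cite{Liu} at infinity (see also \cite{GaS}) and of Li and Zhang \cite{LZ} at inert primes (see \cite{Luo} for maximal parahoric level). A modular generating series requires the singular $T$ as well. These are treated for Shimura curves in \cite{KRY} and in corank one in \cite{Ch}; see also \cite{CZ} for the product of two modular curves, and \cite{BH,Guo} for arithmetic volumes.

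The unitary Shimura varieties in these works are ball quotients \emph{of the first kind}, defined by a Hermitian form over a field. This paper is about those \emph{of the second kind}, defined by a division algebra. They are simple Shimura varieties in the sense of Kottwitz \cite{Ko3}, and Mumford's fake projective plane is an example up to commensurability. In characteristic zero they admit no non-zero special homomorphism, so there are no divisors to intersect. We show that the cycles of top codimension exist all the same, and that their whole generating series satisfies Kudla's prediction.

Here is the setting. Let $k\subset\C$ be an imaginary quadratic field of discriminant $\Delta$, with quadratic character $\eta$. Let $D$ be a central division algebra of degree $n\ge2$ over $k$, with a positive involution $*$ of the second kind, and put $\Herm(D)=\{T\in D: T^*=T\}$. A \emph{Hermitian line} is a free left $D$-module of rank one with a non-degenerate $k$-Hermitian form such that $(bx,y)=(x,b^*y)$. The \emph{moment} $Q(x)\in\Herm(D)$ of a vector $x$ is defined by
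\begin{equation}\label{moment}
(bx,x)=\trd\big(b\,Q(x)\big)\qquad\text{for all }b\in D.
\end{equation}
Over $\R$, a Hermitian line is the $n$-th power of an $n$-dimensional Hermitian space, and $Q$ is the Gram matrix. Fix a Hermitian line $V$ for which this space has signature $(n-1,1)$.

Choose a positive multiple $N$ of $2\Delta$ such that:
\begin{enumerate}
\item[(a)] $D$ contains a $*$-stable maximal $o_k[1/N]$-order $O_D$, and $V$ contains a self-dual $O_D$-lattice $L$;
\item[(b)] at inert $p\nmid N$, the pair $(O_{D,p},*)$ is $M_n(o_{k,p})$ with the conjugate transpose;
\item[(c)] at split $p\nmid N$, the two factors of $D_p$ are matrix algebras over $\Q_p$ or division algebras.
\end{enumerate}
Let $d$ be the product of the primes $p\nmid N$ at which the factors are division algebras. No odd prime of this type is forced to divide $N$. Fix a neat compact open subgroup $K=\prod K_p$ of $U(V)(\A_f)$ and a $K$-invariant $\Q$-valued Schwartz function $\varphi=\otimes\varphi_p$ on $V(\A_f)$. For $p\nmid N$ we take $K_p$ to be the stabilizer and $\varphi_p$ the characteristic function of $L_p$.

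These data give a regular projective moduli scheme $\M$ of relative dimension $n-1$ over a ring $o_H[1/N]$. It parametrizes polarized abelian schemes $A$ of dimension $n^2$ with an action of $O_D$. Let $E$ be a fixed elliptic curve with complex multiplication by $o_k$. For $T\in\Herm(D)$ we consider
\[
\Zed(T)=\{(A,x)\ :\ x\in\Hom_{o_k}(E,A)[1/N],\ \ Q(x)=T\},
\]
weighted by $\varphi$. In \S\ref{moduli} we define an arithmetic degree $\hdeg\Zed(T,v)$, which depends on a positive definite $v\in\Herm_n(\C)$. For positive definite $T$ it is a derived intersection multiplicity. For the other $T\ne0$ it is the integral of a Green current. For $T=0$ we have $\Zed(0)=\M$, and the degree is built from the top arithmetic Chern class of the rank $n$ bundle $\cN$ in which the obstruction to deforming $x$ lies. Over $\C$ this bundle is $\cL^{\oplus n}$, where $\cL$ is the dual of the tautological line bundle of the ball. We put $\delta=\int c_1(\cL)^{n-1}$, the integral being taken over one complex fibre of $\M$.

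On the analytic side, \S\ref{eis} attaches to $\varphi$ an Eisenstein series $\cE(\tau,s)=\sum_T\cE_T(\tau,s)$ of weight $n$ for the group $U(1,1)$ over $D$. Here $\tau=u+iv$ lies in the Hermitian upper half-space of genus $n$, and $\cE(\tau,0)=0$. For $T\neq0$, let $\Diff(T)$ consist of the finite places at which $V$ does not represent $T$, together with $\infty$ if $T$ is not positive definite. Finally, put
\[
\LL=\sum_{p\mid N}\overline\Q\cdot\log p,\qquad
\kappa_l=2\,\frac{L'(1-l,\eta^l)}{L(1-l,\eta^l)}+\sum_{j=1}^{l-1}\frac1j,\qquad
\mathsf A=\sum_{l=1}^n\kappa_l-\sum_{p\mid d}\ \sum_{l=1}^{n-1}\frac{p^l+1}{p^l-1}\log p .
\]
The $L$-functions carry no archimedean factor, and $L(s,\eta^l)=\zeta(s)$ for even $l$.

\begin{maintheorem*}
For every $T\in\Herm(D)$ there is a constant $e_T\in\LL$, independent of $\tau$, such that
\[
\big(\hdeg\Zed(T,v)+e_T\big)\,q^T=-\frac{\delta}{2}\ \cE_T'(\tau,0),\qquad q^T=e^{2\pi i\tr(T\tau)} .
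\]
We have $e_T=0$ unless $T=0$ or $\Diff(T)$ is a single prime dividing $N$. Moreover,
\[
\hdeg\hc_n(\cN)\equiv\delta\cdot\mathsf A\pmod{\LL}.
\]
\end{maintheorem*}

Thus the generating series of the degrees is modular, up to the constants $e_T$. One consequence concerns Kudla--Rapoport cycles of higher signature. Forgetting the action of $O_D$ maps $\M$ to a moduli space of signature $(n^2-n,n)$, and the Kudla--Rapoport cycle of index $m$ on that space pulls back to $\coprod_{\trd T=m}\Zed(T)$. Taking $\tau$ scalar, we see that the sums $\sum_{\trd T=m}\hdeg\Zed(T,v)$ are, modulo $\LL$, the coefficients of a non-holomorphic elliptic modular form of weight $n^2$.

The theorem has two limitations. We construct no model at the primes dividing $N$, so we do not determine the constants $e_T$. We also work only over $\Q$, and not over other totally real fields.

The proof uses three deep results of others. At inert primes and at infinity the algebra splits, so the theorems of Li--Zhang and Liu apply there. The transcendental part of the constant term comes from a theorem of Maillot and R\"ossler \cite{MR}. The general framework of Madapusi \cite{Mad} also allows special cycles indexed by an algebra with involution, but we do not use it.

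The new local problem lies at the primes dividing $d$, and \S\ref{local} solves it for all $n$ and all Hasse invariants. At such a prime $\cN$ is a sum of $n$ line bundles which differ by vertical divisors. We must compare their product with the $n$-th power of one of them. Raynaud's classification of finite group schemes gives enough relations among these divisors, and we extract the answer from a trace of divided difference operators; see Corollary \ref{localcor}. The use of a Frobenius-twisted trace on a polynomial ring was suggested by the computation of volumes of stacks of shtukas in \cite{FYZ}. For $n=2$ the answer involves the quantity $\frac{p+1}{p-1}\log p$ familiar from Shimura curves \cite{KRY}.

In \S\ref{whit} we recall the local identities for $T\ne0$ and find a closed formula for the local factors at $T=0$. In \S\ref{global} we compute the two sides of the theorem globally and compare them. For $T\neq0$ the comparison follows the pattern of \cite{KR,San,BY}.

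\subsection*{Notation}
We identify $(D\otimes\R,*)$ with $M_n(\C)$ and its conjugate transpose. We write $\psi$ for the standard character of $\Q\backslash\A$ and $\gamma$ for Euler's constant. Arithmetic Chow groups and characteristic classes are those of Gillet and Soul\'e \cite{GS}, and $a(\cdot)$ is the map from forms to arithmetic classes. Cycles have coefficients in $\overline\Q$, as in \cite{MR}. On a projective scheme over $o_H[1/N]$, where $H\supset k$, the arithmetic degree is then defined in $\C/\LL$. \emph{We always divide it by $[H:k]$.}

\section{Local geometry at the primes of the division algebra}\label{local}
In this section $p$ is a prime and $B$ is a central division algebra of degree $n$ over $\Q_p$. Its maximal order is $O_B=\Z_{p^n}[\Pi]$, where $\Pi^n=p$ and conjugation by $\Pi$ generates the Galois group of $\Z_{p^n}$. Let $\cO\supset\Z_{p^n}$ be a finite unramified extension of $\Z_p$. Number the embeddings $\chi_i\colon\Z_{p^n}\to\cO$ by $i\in\Z/n$, in such a way that $\Pi$ maps $\chi_i$-eigenspaces to $\chi_{i+1}$-eigenspaces. Define an $n$-cycle $\sigma$ by $\chi_{\sigma(i)}^{\,p}\equiv\chi_i\pmod p$.

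Let $\mathcal X$ be a regular flat $\cO$-scheme with special fibre $Y$, and let $X$ be a $p$-divisible group of height $n^2$ over $\mathcal X$ with an action of $O_B$. The graded pieces of its Hodge filtration decompose into eigenspaces:
\[
\Lie X=\bigoplus\nolimits_i\cL_i,\qquad \Fil X=\omega_{X^\vee}=\bigoplus\nolimits_i\cF_i .
\]
We assume that $X$ is \emph{special}, that is, each $\cL_i$ has rank one. Then each $\cF_i$ has rank $n-1$. Let $Y_i$ be the divisor of $\Pi\colon\cL_i\to\cL_{i+1}$. Since $\Pi^n=p$, we have $\sum Y_i=Y$.

\begin{lemma}\label{raynaud}
There are line bundles $\cA_i$ on $\mathcal X$ with the following properties.
\begin{enumerate}
\item[(i)] $\cA_{\sigma(i)}^{\otimes p}\otimes\cA_i^{-1}\simeq\cO_{\mathcal X}(Y_i)$ and $\cL_i|_{Y_i}\simeq\cA_i|_{Y_i}$.
\item[(ii)] In the Grothendieck group of coherent sheaves supported on $Y$, the cokernel of $\Pi\colon\cL_i\oplus\cF_i\to\cL_{i+1}\oplus\cF_{i+1}$ has the same class as $\cA_{\sigma(i)}^{\otimes p}|_Y$.
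\end{enumerate}
\end{lemma}
\begin{proof}
The group $G=X[\Pi]$ is an $\mathbb F_{p^n}$-vector space scheme of order $p^n$ with \'etale generic fibre. By \cite[Proposition 1.2.2 and Th\'eor\`eme 1.4.1]{Ray}, it is given by line bundles $\cA_i$ and maps
\[
\alpha_i\colon\cA_i\to\cA_{\sigma(i)}^{\otimes p},\qquad\beta_i\colon\cA_{\sigma(i)}^{\otimes p}\to\cA_i,
\]
whose composite is $p$ times a unit. Namely, $G$ is cut out of the total space of $\bigoplus\cA_i$ by the equations $y_{\sigma(i)}^p=\alpha_i(y_i)$, and the roots of unity of order dividing $p^n-1$ act on $y_i$ through $\chi_i$. The Cartier dual is described in the same way by the $\cA_i^{-1}$ and the transposes of the $\beta_i$. Hence
\[
\omega_G=\bigoplus\coker(\alpha_i^\vee),\qquad\omega_{G^\vee}=\bigoplus\coker(\beta_i).
\]
Now $G$ is the kernel of $\Pi$ and $G^\vee$ is the kernel of $\Pi^\vee$. So these two modules are also the cokernels of the maps induced by $\Pi$ on $\omega_X$ and on $\omega_{X^\vee}$. Comparing eigenspaces gives
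\[
\cL_i^{-1}|_{Y_i}\simeq\coker(\alpha_i^\vee),\qquad\coker(\cF_i\to\cF_{i+1})\simeq\coker(\beta_i).
\]
The first isomorphism shows that $\alpha_i$ has divisor $Y_i$, and proves (i). It follows that $\coker(\cL_i\to\cL_{i+1})=\cL_i(Y_i)|_{Y_i}\simeq\coker(\alpha_i)$. The class in (ii) is therefore that of $\coker(\alpha_i\beta_i)$.
\end{proof}

\subsection{Local intersection numbers}
We first study the relations of Lemma \ref{raynaud}(i) abstractly. Put $\nu_i=p\mu_{\sigma(i)}$, and let $\cR$ be the graded quotient of $\Q[\ell_0,\dots,\ell_n,\mu_0,\dots,\mu_{n-1}]$ by
\begin{equation}\label{rel}
\ell_i+\nu_i=\ell_{i+1}+\mu_i,\qquad\ell_i\,\nu_i=\ell_{i+1}\,\mu_i\qquad(0\le i<n).
\end{equation}
Write $y_i=\nu_i-\mu_i=\ell_{i+1}-\ell_i$. The second relation is then equivalent to $y_i(\ell_i-\mu_i)=0$. The $y_i$ and the $\mu_i$ have the same span, because $p>1$. Let $I$ be the ideal that they generate, and put $t=\sum y_i=\ell_n-\ell_0$.

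\begin{lemma}\label{dimone}
The part of $I/tI$ of degree $n$ is spanned by $y_0\cdots y_{n-1}$.
\end{lemma}
\begin{proof}
Let $J$ be a non-empty set of indices. We claim that the forms $\ell_i-\mu_i$ for $i\in J$, the forms $y_j$ for $j\notin J$, and $t$ together span $\cR_1$. Consider a common zero. If $j\notin J$, then $\nu_j=\mu_j$. If $i\in J$ and $i'$ is the next element of $J$ in cyclic order, then $\nu_i=\ell_{i+1}=\ell_{i'}=\mu_{i'}$. So the tuple $(p\mu_i)$ is a permutation of $(\mu_i)$. Thus all $\mu_i$ vanish, and then all $\ell_i$ vanish. This proves the claim.

Put $y_J=\prod_{i\in J}y_i$. The claim gives $y_J\cR_1\subset tI+\sum_{j\notin J}\Q\,y_{J\cup\{j\}}$, and the lemma follows by iterating.
\end{proof}

\begin{theorem}\label{ringthm}
In $\cR$ we have
\[
\ell_0\ell_1\cdots\ell_{n-1}\ \equiv\ \ell_0^n-\Big(\sum_{l=1}^{n-1}\frac1{p^l-1}\Big)\,t\,\ell_0^{n-1}\pmod{tI}.
\]
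\end{theorem}
\begin{proof}
We compare both $f_1=\ell_0\cdots\ell_{n-1}$ and $\ell_0^n$ with $f_0=\prod_j(\ell_0-\mu_j)$.

\medskip\noindent\emph{Step 1: comparison of $f_0$ with $\ell_0^n$.}
For an indeterminate $u$, the relations \eqref{rel} say that $(u-\ell_i)(u-\nu_i)=(u-\ell_{i+1})(u-\mu_i)$. Applying them in turn gives $(u-\ell_0)\prod(u-p\mu_j)=(u-\ell_n)\prod(u-\mu_j)$. Hence
\[
(u-\ell_0)\Big(\prod(u-p\mu_j)-\prod(u-\mu_j)\Big)\equiv-t\,u^n\pmod{tI}.
\]
Comparing coefficients, the elementary symmetric functions satisfy $(-1)^l(p^l-1)e_l(\mu)\equiv-t\ell_0^{l-1}$ for $1\le l\le n$. Therefore
\begin{equation}\label{f0}
f_0\equiv\ell_0^n-\Big(\sum_{l=1}^{n}\frac1{p^l-1}\Big)\,t\,\ell_0^{n-1}\pmod{tI}.
\end{equation}
It remains to show that $f_1-f_0\equiv t\ell_0^{n-1}/(p^n-1)$.

\medskip\noindent\emph{Step 2: a family of functionals on $\cR_n$.}
On $\Q[z,x_0,\dots,x_{n-1}]$ define $\partial_ig=(g-s_ig)/(z-x_i)$, where $s_i$ exchanges $z$ and $x_i$. Thus
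\begin{equation}\label{dd}
\partial_i(z^cx_i^a)=\sum_{a\le b<c}z^{a+c-1-b}x_i^b=-\partial_i(z^ax_i^c)\qquad(c\ge a).
\end{equation}
For the moment, treat the $\ell_i,\mu_i,\nu_i$ as independent variables. To a monomial $f=\ell^{e}\mu^{b}\nu^{b'}$ attach the operator
\[
\Gamma_f=x^{b}\,z^{e_n}\,\partial_{n-1}\,z^{e_{n-1}}\cdots z^{e_1}\,\partial_0\,z^{e_0}\,x^{b'},
\]
and extend linearly. The operator $\partial_i$ commutes with $z+x_i$, with $zx_i$, and with $x_j$ for $j\neq i$. So $\Gamma_f=0$ when $f$ lies in the ideal generated by \eqref{rel}.

Let $F$ be the ring automorphism that fixes $z$ and sends $x_{\sigma(i)}$ to $p^{-1}x_i$. For $f$ of degree $n$ and an integer $C\ge1$, put
\[
\Theta_C(f)=\sum_{0\le c<C}\ \sum_{a\in\Z_{\ge0}^n}[z^cx^a]\,F\Gamma_f(z^cx^a)
=\sum_{0\le c<C}\ \sum_a p^{-|a|}\,[z^cx^{a'}]\,\Gamma_f(z^cx^a).
\]
Here brackets denote coefficients, and $a'_{\sigma(i)}=a_i$. By \eqref{dd} the coefficients grow polynomially in $c+|a|$, so the sum converges absolutely.

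The sum over $a$ is a trace. Shifting the index $a_i$ shows that it is unchanged when a factor $x_i$ is moved from the right end of the operator to the left end. Since $x_iF=F\circ px_{\sigma(i)}$, we get $\Theta_C(\nu_ig)=\Theta_C(p\mu_{\sigma(i)}g)$. So $\Theta_C$ is well defined on $\cR_n$.

As $\sigma$ is an $n$-cycle, $a'=a$ holds only when $a=(m,\dots,m)$. We put $\theta=\sum_{m\ge0}p^{-nm}$.

\medskip\noindent\emph{Step 3: multiples of $t$.}
Let $g$ be a monomial of degree $n-1$ in the $\ell_i$ and $\mu_i$. We have $\Gamma_{tg}=z\Gamma_g-\Gamma_gz$, so the sum over $c$ telescopes:
\[
\Theta_C(tg)=-\sum_ap^{-|a|}\,[z^{C-1}x^{a'}]\,\Gamma_g(z^Cx^a).
\]
The terms with $|a|>C/4$ contribute $o(1)$ as $C\to\infty$. Suppose that $|a|\le C/4$, and follow a chain of monomials that leads from $z^Cx^a$ to $z^{C-1}x^{a'}$. When $\partial_i$ is applied, the total degree is at least $C+|a|-n$ and the degree in $x$ is at most $|a|+|a'|$. For large $C$, the exponent of $z$ therefore exceeds $a_i$.

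By \eqref{dd}, no exponent of an $x_i$ ever decreases along the chain. But $|a'|=|a|$. So the coefficient is $1$ if $a'=a$ and $g$ involves no $\mu_i$, and it is $0$ otherwise. Thus
\begin{equation}\label{lim}
\lim_{C\to\infty}\Theta_C=0\ \text{ on }(tI)_n,\qquad\lim_{C\to\infty}\Theta_C(t\ell_0^{n-1})=-\theta .
\end{equation}
In particular $t\ell_0^{n-1}\notin tI$. Since $f_1-f_0\in I$, Lemma \ref{dimone} gives $f_1-f_0\equiv\rho\,t\ell_0^{n-1}$ for some $\rho\in\Q$.

\medskip\noindent\emph{Step 4: the values at $f_0$ and $f_1$.}
We have $\partial_iz-x_i\partial_i=1$. Applying this for $i=0,1,\dots,n-1$ in turn shows that $\Gamma_{f_0}$ is the identity. Hence $\Theta_C(f_0)=C\theta$.

Next, $\Gamma_{f_1}=(\partial_{n-1}z)\cdots(\partial_0z)$, and \eqref{dd} gives
\[
\partial_i(z\cdot z^cx_i^a)=
\begin{cases}\ \ \sum_{a\le b\le c}z^{a+c-b}x_i^b,&c\ge a,\\[2pt]
-\sum_{c<b<a}z^{a+c-b}x_i^b,&c<a.\end{cases}
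\]
In such a step the sum of the squares of the exponents cannot increase. It is preserved only if $c\ge a$ and $b\in\{a,c\}$, and then the exponent of $z$ does not increase.

A chain from $z^cx^a$ to $z^cx^{a'}$ ends with the same sum of squares and the same exponent of $z$ as it began. So it is constant. The coefficient is therefore $1$ if $a=(m,\dots,m)$ with $m\le c$, and $0$ otherwise. Thus
\[
\Theta_C(f_1)=\sum_{m<C}(C-m)\,p^{-nm}=C\theta-\frac{\theta}{p^n-1}+o(1).
\]
Comparison with \eqref{lim} gives $\rho=1/(p^n-1)$. Together with \eqref{f0}, this proves the theorem.
\end{proof}

Now let $\M$ be a regular flat projective scheme over a ring of $S$-integers, and suppose that $\mathcal X$ is its base change to the completion $\cO$ at a prime $\fP$. Let $\cL$ and $\cF$ be Hermitian bundles on $\M$ that restrict to $\cL_0$ and $\cF_0$. For $0\le i\le n$, use $\Pi^i$ to modify them along $Y$ to bundles $\cL^{(i)}$ and $\cF^{(i)}$ that restrict to $\cL_i$ and $\cF_i$. The metrics are unchanged.

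\begin{corollary}\label{localcor}
Let $t_\fP\in\hCH{}^1(\M)$ be the class of $Y$, and let $\ell=\hc_1(\cL)$. Then
\begin{align}
\hch(\cL^{(i)}\oplus\cF^{(i)})&=\hch(\cL\oplus\cF)+i\,t_\fP,\label{chshift}\\
\prod_{i=0}^{n-1}\hc_1(\cL^{(i)})&=\ell^n-\Big(\sum_{l=1}^{n-1}\frac1{p^l-1}\Big)\,t_\fP\,\ell^{n-1}.\label{prodshift}
\end{align}
\end{corollary}
\begin{proof}
The product of an arithmetic class with a cycle supported on $Y$ depends only on the image of that class in the Chow group of $\mathcal X$. In particular $t_\fP$ kills all such cycles.

Define vertical $\Q$-divisors $\mu_i$ by the invertible linear system $p\mu_{\sigma(i)}-\mu_i=Y_i$. By Lemma \ref{raynaud}(i), $\mu_i$ represents $c_1(\cA_i)$ on $\mathcal X$, and $Y_i\cdot(\hc_1(\cL^{(i)})-\mu_i)=0$. So $\ell_i\mapsto\hc_1(\cL^{(i)})$ defines a homomorphism $\cR/tI\to\hCH{}^*(\M)$, and \eqref{prodshift} follows from Theorem \ref{ringthm}.

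In passing from $i$ to $i+1$, the left side of \eqref{chshift} changes by the Chern character with supports of the cokernel of $\Pi$. By Lemma \ref{raynaud}(ii), this is $\exp(p\mu_{\sigma(i)})\cdot t_\fP=t_\fP$.
\end{proof}

\begin{remark}
For $n=2$, the bundle $\cL_0$ has degree $1$ on the components of $Y_0$ in Drinfeld's half-plane, and degree $-p$ on the others. These are the two values found for special divisors in \cite[\S2]{San}. Formula \eqref{prodshift} reduces in this case to $1=-(1-p)/(p-1)$.
\end{remark}

\section{Closed formulas for local Whittaker functions}\label{whit}
Let $G$ be the group over $\Q$ of those $g\in GL_2(D)$ with $gwg^*=w$, where $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then $G(\R)=U(n,n)$. Let $P$ be the parabolic subgroup generated by the elements $\mathbf m(a)=\mathrm{diag}(a,a^{*-1})$ and $\mathbf n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, with $b\in\Herm(D)$. Fix a unitary Hecke character $\chi$ of $k$, unramified outside $N$, that restricts to $\eta^n$ on $\A^\times$.

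Let $p\le\infty$ and let $V_p$ be a Hermitian line over $D_p$. Give $V_p$ and $\Herm(D_p)$ the measures that are self-dual for $\psi(\tr_{k/\Q}(x,y))$ and $\psi(\trd(TT'))$. The map $Q$ is a submersion on the set of generators of $V_p$, and $U(V_p)$ acts simply transitively on each fibre. The quotient of the two measures is thus a Haar measure $dh$ on $U(V_p)$. It does not depend on the fibre, because $a\in D_p^\times$ scales both measures by $|\Nrd a|_k^n$. All volumes below refer to $dh$.

The Weil representation of $G(\Q_p)$ on the Schwartz functions on $V_p$ is given by
\begin{gather*}
\omega(\mathbf m(a))\phi(x)=\chi(\Nrd a)\,|\Nrd a|_k^{n/2}\,\phi(a^*x),\\
\omega(\mathbf n(b))\phi(x)=\psi\big(\trd(bQ(x))\big)\,\phi(x),\qquad\omega(w)\phi=\epsilon_p\,\widehat\phi,
\end{gather*}
where $\epsilon_p$ is the Weil index of the quadratic form $(x,x)$. If $p$ is not split, then $D_p$ is a matrix algebra and this is the usual representation \cite{Ku94}. If $p$ is split, then $G(\Q_p)=GL_2(D_{\mathfrak p})$ for a prime $\mathfrak p\mid p$ of $k$. A partial Fourier transform then turns $\omega$ into a twist of the linear action on $D_{\mathfrak p}^2$.

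We apply this to $\varphi_p$ on $V\otimes\Q_p$ for finite $p$. At infinity we apply it to the Gaussian $\varphi_\infty(x)=e^{-2\pi(x,x)}$ on the \emph{positive definite} line. Choose maximal compact subgroups $K'_p$ with $G(\Q_p)=P(\Q_p)K'_p$, taking $K'_p=G(\Z_p)$ for $p\nmid N$ and $K'_\infty=U(n)\times U(n)$. Put
\[
\Phi_p(g,s)=|\Nrd a|_k^s\cdot\big(\omega(g)\varphi_p\big)(0)\qquad\text{for }g\in\mathbf n(b)\mathbf m(a)K'_p .
\]
For $p\nmid N$ we have $\epsilon_p=1$, and $\Phi_p$ is $K_p'$-invariant. With $g_\tau=\mathbf n(u)\mathbf m(v^{1/2})$, define
\begin{align*}
W_{T,p}(s)&=\int_{\Herm(D_p)}\Phi_p(w\mathbf n(b),s)\,\psi(-\trd(Tb))\,db,\\
W_{T,\infty}(\tau,s)&=\det(v)^{-n/2}\int_{\Herm_n(\C)}\Phi_\infty(w\mathbf n(b)g_\tau,s)\,\psi(-\tr(Tb))\,db,
\end{align*}
first for large $\mathrm{Re}(s)$ and then by analytic continuation.

The next lemma is the local Siegel--Weil formula, cf.\ \cite[\S5.3]{KRY} and \cite[\S2]{BY}. We include the proof since $D_p$ need not be split.

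\begin{lemma}\label{lsw}
Let $p$ be finite and $T$ invertible. Then $W_{T,p}(s)\in\overline\Q[p^{s},p^{-s}]$. If $T=Q(x)$ with $x\in V_p$, then
\[
W_{T,p}(0)=\epsilon_p\int_{U(V_p)}\varphi_p(h^{-1}x)\,dh .
\]
If $V_p$ does not represent $T$, then $W_{T,p}(0)=0$.
\end{lemma}
\begin{proof}
The function $\Phi_p(w\mathbf n(b),s)$ is invariant under $b\mapsto aba^*$ for $a$ in a small compact open subgroup of $D_p^\times$. So we may replace $\psi(-\trd(Tb))$ by its average over that subgroup. The orbit of $T$ is compact and open, so the average has compact support in $b$. Hence $W_{T,p}(s)$ is the integral over any sufficiently large lattice $\Lambda$ that is stable under the subgroup. This gives the first assertion.

At $s=0$, substitute $\Phi_p(w\mathbf n(b),0)=\epsilon_p\int\varphi_p(x)\psi(\trd(bQ(x)))\,dx$. The result is $\epsilon_p\vol(\Lambda^\perp)^{-1}$ times the integral of $\varphi_p$ over $Q^{-1}(T+\Lambda^\perp)$. Now let $\Lambda^\perp$ shrink.
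\end{proof}

For $p\nmid Nd$ and $T$ unimodular at $p$, the classical density formulas \cite{Sh2} give
\begin{equation}\label{unram}
W_{T,p}(s)=\prod_{l=1}^nL_p(2s+l,\eta^l)^{-1},\qquad\vol(K_p)=\prod_{l=1}^nL_p(l,\eta^l)^{-1}.
\end{equation}
At infinity, $W_{T,\infty}(\tau,s)$ is entire for invertible $T$. If $T$ has $j$ negative eigenvalues, it vanishes to order at least $j$ at $s=0$. If $T>0$, then
\begin{equation}\label{archvalue}
W_{T,\infty}(\tau,0)=\epsilon_\infty\vol(U(n))\,q^T .
\end{equation}
For these facts see \cite{Sh1} and \cite[\S4A]{Liu}.

We now recall the two local identities for the derivative. For an odd inert prime $p$, let $\mathrm{RZ}$ be the Rapoport--Zink space of principally polarized unitary $p$-divisible groups of signature $(n-1,1)$, over $W=W(\overline{\mathbb F}_p)$. Its special homomorphisms form an $n$-dimensional Hermitian space $\mathbb V$ whose determinant has odd valuation. If $\mathbf x\in\mathbb V^n$ has invertible Gram matrix $T$, put
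\[
\Int_p(T)=\chi\big(\mathrm{RZ},\ \cO_{Z(\mathbf x_1)}\otimes^{\mathbf L}\cdots\otimes^{\mathbf L}\cO_{Z(\mathbf x_n)}\big),
\]
where the $Z(\mathbf x_i)$ are the local Kudla--Rapoport divisors.

At infinity, write $V\otimes\R=V_0^n$ and let $\ball$ be the ball of negative lines in $V_0$. For $y\in V_0$ and $z\in\ball$, let $y_z$ be the projection of $y$ to $z$. Kudla's Green function is $\xi(y)=-\Ei(4\pi(y_z,y_z))$. For $x=(x_1,\dots,x_n)\in V\otimes\R$ with invertible moment, let $\xi(x)$ be the star product $\xi(x_1)*\cdots*\xi(x_n)$.

\begin{theorem}[Li--Zhang, Liu]\label{known}
Let $T$ be invertible.
\begin{enumerate}
\item[(i)] If $p\nmid N$ is inert and $\Nrd T$ has odd valuation at $p$, then
\[W'_{T,p}(0)=\vol(K_p)\cdot\Int_p(T)\cdot\log p^2 .\]
\item[(ii)] If $T=Q(x)$ with $x\in V\otimes\R$, then
\[W'_{T,\infty}(\tau,0)=\epsilon_\infty\vol(U(n))\cdot\int_\ball\xi(v^{1/2}x)\cdot q^T .\]
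\end{enumerate}
\end{theorem}
Part (i) is \cite[Theorem 3.4.1]{LZ}, combined with the relation between Whittaker functions and representation densities in \cite[Proposition 10.1]{KR}. Part (ii) is \cite[Theorem 4.17]{Liu}. Our normalization is that of part II of \cite{Ch}, in which the Whittaker function is divided by its value \eqref{archvalue} at positive definite matrices.

We turn to $T=0$.

\begin{proposition}\label{zeroterm}
Up to non-zero factors that are independent of $s$ and $\tau$,
\begin{align*}
W_{0,\infty}(\tau,s)&=\det(v)^{-s}\;2^{-2ns}\prod_{l=1}^n\frac{\Gamma(2s+1-l)}{\Gamma(s+l)\,\Gamma(s+1-l)},\\
W_{0,p}(s)&=r_p(s)\prod_{l=1}^n\frac{L_p(2s+1-l,\eta^l)}{L_p(2s+l,\eta^l)} .
\end{align*}
Here $r_p=1$ for $p\nmid Nd$, with no extra factor, and $r_p\in\overline\Q(p^{-s})$ for $p\mid N$. For $p\mid d$,
\[
r_p(s)=\prod_{l=1}^{n-1}\frac{1-p^{l-2s}}{1-p^{-l-2s}} .
\]
\end{proposition}
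\begin{proof}
The archimedean integral is a constant times $\det(v)^s\int\det(b+\tau)^{-n}|\det(b+\tau)|^{-2s}\,db$, which is evaluated in \cite[\S1]{Sh1}. For $p\nmid Nd$ the assertion is the Gindikin--Karpelevich formula, cf.\ \cite{Sh2}. For $p\mid N$, the integral is a Laurent series in $p^{-s}$ with algebraic coefficients. It is a rational function by the rationality of intertwining operators \cite[IV.1]{Wal}.

Let $p\mid d$, and identify $\Herm(D_p)$ with the division algebra $B=D_{\mathfrak p}$. If $b\in O_B$, then $w\mathbf n(b)\in K'_p$. Otherwise $w\mathbf n(b)\in\mathbf n(-b^{-1})\mathbf m(b^{-1})K'_p$. Hence $\Phi_p(w\mathbf n(b),s)=\max(1,|\Nrd b|_p)^{-2s-n}$, and
\[
\frac{W_{0,p}(s)}{\vol(O_B)}=1+\sum_{j\ge1}\big(p^{nj}-p^{n(j-1)}\big)\,p^{-j(2s+n)}=\frac{1-p^{-n-2s}}{1-p^{-2s}} .
\]
Since $p$ is split, this is the stated formula.
\end{proof}

\begin{corollary}\label{logder}
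The function
\[
c_0(s)=2^{-2ns}\prod_{l=1}^n\frac{\Gamma(2s+1-l)\,L(2s+1-l,\eta^l)}{\Gamma(s+l)\,\Gamma(s+1-l)\,L(2s+l,\eta^l)}\ \prod_{p\mid d}r_p(s)
\]
is holomorphic and non-zero at $s=0$, and
\[
\frac{c_0'(0)}{2\,c_0(0)}=\mathsf A-n\log(4\pi e^\gamma)+\lceil n/2\rceil\log|\Delta| .
\]
\end{corollary}
\begin{proof}
Put $\Psi_l=\Gamma'(l)/\Gamma(l)=\sum_{j<l}1/j-\gamma$. Near $s=0$, the function $\Gamma(s+1-l)$ is a constant times $s^{-1}(1+\Psi_ls+\cdots)$. So each quotient of gamma functions is finite and non-zero at $0$, with logarithmic derivative $2\Psi_l-\Psi_l-\Psi_l=0$. The $L$-values are finite and non-zero because $\eta^l$ has the parity of $l$. If $\mathfrak f_l$ is the conductor of $\eta^l$, the functional equation gives
\[
\frac{L'}{L}(l,\eta^l)=-\frac{L'}{L}(1-l,\eta^l)+\log\frac{2\pi}{\mathfrak f_l}-\Psi_l .
\]
Finally, $r_p'(0)/2r_p(0)=-\sum_{l=1}^{n-1}\frac{p^l+1}{p^l-1}\log p$ for $p\mid d$. Adding these terms gives the result.
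\end{proof}

\section{Global cycles and the Eisenstein series}\label{global}
\subsection{Preliminaries on Hermitian lines}
Every non-zero $T\in\Herm(D)$ is invertible. It defines a Hermitian line $V_T=D$ with $(x,y)=\trd(xTy^*)$, in which $Q(1)=T$. A Hermitian line represents $T$ exactly when it is isometric to $V_T$.

There is one isometry class of Hermitian lines at a split prime. At a non-split prime there are two, distinguished by $\eta_p(\Nrd T)$. At infinity the classes are given by the signature. The Hasse principle holds; see \cite[Chapter 10, \S6]{Sch}.

The signs $\eta_p(\Nrd T)$ have product $1$, while the signs of $V$ at the finite places have product $-1$. Hence $\Diff(T)$ is non-empty. It contains no split prime.

The Weil indices of $V$ have product $1$. Replacing $V\otimes\R$ by the definite line changes the signature of the underlying quadratic form by $4n$. So the indices of \S\ref{whit} satisfy
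\begin{equation}\label{weil}
\prod\nolimits_{p\le\infty}\epsilon_p=(-1)^n .
\end{equation}

Write $U=U(V)$ and $\mathrm{Sh}=U(\Q)\backslash\ball\times U(\A_f)/K$. Put $\vol(K)=\prod_p\vol(K_p)$, where the Euler product for $L(1,\eta)$ arising from \eqref{unram} is interpreted as its value.

\begin{lemma}\label{degree}
The number $\delta=\int_{\mathrm{Sh}}c_1(\cL)^{n-1}$ satisfies $-\delta/2=(-1)^n\,\vol(K)^{-1}\vol(U(n))^{-1}$.
\end{lemma}
\begin{proof}
The self-dual measures multiply to the Tamagawa measures of $V(\A)$ and $\Herm(D)(\A)$. So the measures $dh$ come from one rational gauge form, and their product is the Tamagawa measure of $U(\A)$. The Tamagawa number of $U$ is $2$, cf.\ \cite{Ko1}. If $\mathrm{Sh}=\coprod\Gamma_j\backslash\ball$, it follows that $\sum_j\vol(\Gamma_j\backslash U(n-1,1))=2/\vol(K)$.

Let $\beta=\mathrm{diag}(1,\dots,1,-1)$. The map $X\mapsto X\beta$ preserves the measure on $M_n(\C)$, and it intertwines the differentials at the identity of $x\mapsto x\beta x^*$ and $x\mapsto xx^*$. So the measures on $U(n-1,1)$ and $U(n)$ are compatible in the sense of Hirzebruch proportionality. The curvature of $\cL$ is opposite to that of $\cO(1)$ on the compact dual $\mathbb P^{n-1}$, which has degree one. Thus $\Gamma_j\backslash\ball$ contributes $(-1)^{n-1}\vol(\Gamma_j\backslash U(n-1,1))/\vol(U(n))$ to $\delta$.
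\end{proof}

\subsection{The moduli problem, its uniformizations and its arithmetic volume}\label{moduli}
Choose a number field $H\supset\Q(\mu_{|\Delta|})\supset k$ that splits $D$ and is unramified at the primes dividing $d$. Put $R=o_H[1/N]$. We also require an elliptic curve $E$ over $R$ with an action of $o_k$ of signature $(1,0)$. Such a field exists, because the stack of these elliptic curves is finite \'etale over $o_k$. For an $o_k\otimes R$-module, the superscripts $+$ and $-$ denote the summands on which $o_k$ acts through the structure map and through its conjugate.

\begin{definition}
For an $R$-scheme $S$, let $\M(S)$ be the set of isomorphism classes of the following data.
\begin{enumerate}
\item[(i)] An abelian scheme $A/S$ of dimension $n^2$, up to isogenies whose degree divides a power of $N$.
\item[(ii)] An action $\iota\colon O_D\to\End(A)[1/N]$ such that $\iota(b)$ has characteristic polynomial $P_b^{\,n-1}\,\overline P_b$ on $\Lie A$. Here $P_b$ is the reduced characteristic polynomial of $b$.
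\item[(iii)] A polarization $\lambda$ that is invertible in this isogeny category and whose Rosati involution induces $*$.
\item[(iv)] A level structure: an orbit under $K_N=\prod_{p\mid N}K_p$ of $D$-linear isometries
\[\textstyle\varrho\colon\prod_{p\mid N}\Hom_k(V_pE,V_pA)\to\prod_{p\mid N}V\otimes\Q_p .\]
\end{enumerate}
Here $V_pE$ and $V_pA$ are rational Tate modules, and homomorphisms carry the form $(x,y)=\lambda_E^{-1}\,y^\vee\lambda\,x$.
\end{definition}

This is a moduli problem of PEL type. It is represented by a scheme that is projective over $R$, since $D$ is a division algebra, and smooth of relative dimension $n-1$ over $R[1/d]$; see \cite[\S5]{Ko2} and \cite[Chapter 6]{RZ}.

Let $\fP\mid d$ lie above the prime $\mathfrak p$ of $k$. Then $X=A[\overline{\mathfrak p}{}^\infty]$ is a special group in the sense of \S\ref{local}, with $\Lie X=(\Lie A)^-$, and it controls the deformations of $A$. The local model depends only on $O_B\otimes\Z_{p^n}$, so it is that of Drinfeld's half-space \cite[3.69]{RZ}. Thus $\M$ is semistable at $\fP$. In particular, $\M$ is flat and regular.

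Consider an embedding $H\to\C$ that extends $k\subset\C$. At a complex point, the line $\Hom_k(H_1(E,\Q),H_1(A,\Q))$ is everywhere locally isometric to $V$. The Hasse principle then identifies the complex fibre with $\mathrm{Sh}$. The remaining fibres are the complex conjugates of these.

Let $\Fil$ denote the Hodge filtration in de Rham homology, and put
\[
\cN=\Hom\big(\Fil E,(\Lie A)^-\big),\qquad\cK=\Hom\big(\Fil E,(\Fil A)^-\big).
\]
These bundles have ranks $n$ and $n^2-n$. We give them the Hodge metrics defined by the polarizations. On $\mathrm{Sh}$ we have $\cN=\cL^{\oplus n}$, and the section of $\cL$ over $\ball$ defined by $y\in V_0$ has squared norm $-(y_z,y_z)$.

Write $\varphi_N=\otimes_{p\mid N}\varphi_p$. For $T\ne0$, let $\Zed(T)$ parametrize points of $\M$ together with an $x\in\Hom_{o_k}(E,A)[1/N]$ such that $Q(x)=T$ and $\varphi_N(\varrho(x))\neq0$. The moment is defined by \eqref{moment}. As in \cite[Proposition 2.9]{KR}, the map $\Zed(T)\to\M$ is finite and unramified.

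\begin{lemma}\label{support}
If $T\ne0$ and $\Zed(T)$ is non-empty, then $\Diff(T)=\{p\}$ for an inert prime $p\nmid N$, and $\Zed(T)$ is supported above $p$.
\end{lemma}
\begin{proof}
Take a geometric point $(A,x)$ of characteristic $p\ge0$. The form on $\Hom_{o_k}(E,A)$ is positive definite, so $T>0$. Let $\ell\neq p$ be a prime. The line $\Hom_k(V_\ell E,V_\ell A)$ represents $T$. It is isometric to $V\otimes\Q_\ell$: for $\ell\mid N$ by the level structure, and for $\ell\nmid N$ because it contains a self-dual lattice. So the non-empty set $\Diff(T)$ can contain only $p$.
\end{proof}

At such a prime, $O_{D,p}=M_n(o_{k,p})$. So $A[p^\infty]=X^n$, where $X$ is a principally polarized unitary $p$-divisible group of signature $(n-1,1)$, and $x$ becomes a tuple $(x_1,\dots,x_n)$ of maps $E[p^\infty]\to X$. By rigidity, the $x_i$ extend as quasi-homomorphisms to the formal completion of $\M$ along $\Zed(T)$. Let $Z(x_i)$ be the locus in that completion where $x_i$ is a homomorphism. Then $\Zed(T)=\bigcap Z(x_i)$. So special divisors do exist formally around $\Zed(T)$.

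\begin{definition}\label{degdef}
For $T\neq0$, put
\begin{align*}
\hdeg\Zed(T,v)={}&\frac1{[H:k]}\sum_{\fP}\ \sum_{C}\varphi_N(\varrho(x))\ \chi\big(C,\ \cO_{Z(x_1)}\otimes^{\mathbf L}\cdots\otimes^{\mathbf L}\cO_{Z(x_n)}\big)\log\mathrm N\fP\\
&+\int_{\mathrm{Sh}}\ \sum_{x\in V,\ Q(x)=T}\varphi(h^{-1}x)\ \xi(v^{1/2}x).
\end{align*}
Here $C$ runs over the connected components of $\Zed(T)$ above $\fP$, and $\chi$ is an alternating sum of lengths over $R_\fP$. For $T=0$, put
\[
\hdeg\Zed(0,v)=\varphi(0)\Big(\hdeg\hc_n(\cN)-\delta\log\det(4\pi e^\gamma v)\Big),
\]
where we choose any representative in $\C$ for $\hdeg\hc_n(\cN)$.
\end{definition}

The factor $4\pi e^\gamma v$ is dictated by the Green function, since $\xi(y)=-\log\big(4\pi e^\gamma|(y_z,y_z)|\big)+o(1)$ as $y\to0$.

For $p\le\infty$ and $\Diff(T)=\{p\}$, choose $x\in V(\A_f^p)$ with $Q(x)=T$, where $\A_f^\infty$ means $\A_f$. Define the finite sum
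\[
\mathrm{O}^p(T)=\sum_{h\in U(\A_f^p)/K^p}\varphi^p(h^{-1}x).
\]

\begin{theorem}\label{geom}
Let $T\neq0$.
\begin{enumerate}
\item[(i)] If $\Diff(T)=\{p\}$ for a prime $p\nmid N$, then $\hdeg\Zed(T,v)=\mathrm O^p(T)\cdot\Int_p(T)\cdot\log p^2$.
\item[(ii)] If $\Diff(T)=\{\infty\}$ and $T$ has signature $(n-1,1)$, then $T=Q(x)$ for some $x\in V$, and $\hdeg\Zed(T,v)=\mathrm O^\infty(T)\int_\ball\xi(v^{1/2}x)$.
\item[(iii)] In all other cases $\hdeg\Zed(T,v)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
By the Hasse principle, $V$ represents $T$ exactly in case (ii). The group $U(\Q)$ then acts simply transitively on the vectors of moment $T$, and (ii) follows by unfolding the integral. Together with Lemma \ref{support}, this also gives (iii).

For (i), fix $\fP\mid p$. Let $\breve R$ be the completed strict henselization of $R_\fP$, which is finite flat of degree $e_\fP$ over $W$. Over $\breve R$, the group $E[p^\infty]$ is the canonical lift of its special fibre.

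Let $\mathbf A=D\otimes_kE_{\overline{\mathbb F}_p}$, an abelian variety up to isogeny. Give it the polarization for which $\Hom_k(E,\mathbf A)=V_T$. Since $\Nrd T$ has odd valuation at $p$, there is an $\mathbf x\in\mathbb V^n$ with Gram matrix $T$. It identifies $\mathbf A[p^\infty]$, up to isogeny and with its polarization, with the $n$-th power of the framing object of $\mathrm{RZ}$.

A point $(A,x)$ of $\Zed(T)$ carries the quasi-isogeny $\mathbf A\to A$ given by $b\otimes e\mapsto\iota(b)x(e)$. This is the unique $D$-linear quasi-isogeny that takes $1\in V_T$ to $x$. It respects the polarizations, because $Q(x)=T$, and it extends to the formal completion by rigidity.

By the Serre--Tate theorem, as in \cite[Chapter 6]{RZ} and \cite[Proposition 6.3]{KR}, a point of $\M$ with such a quasi-isogeny amounts to two pieces of data. One is a point of $\mathrm{RZ}\otimes_W\breve R$. The other is a $K^p$-orbit of isometries $\varrho^p\colon V_T(\A_f^p)\to V(\A_f^p)$. The conditions on $x$ away from $p$ say that $\varphi^p(\varrho^p(1))\neq0$, and the locus $Z(x_i)$ corresponds to $Z(\mathbf x_i)$.

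So, over $\breve R$, the completion of $\M$ along $\Zed(T)$ is a disjoint union of copies of the completion of $\mathrm{RZ}\otimes_W\breve R$ along $\bigcap Z(\mathbf x_i)$. The weighted number of copies is $\mathrm O^p(T)$, and each has Euler characteristic $e_\fP\Int_p(T)$. Finally, $\sum_{\fP\mid p}e_\fP\log\mathrm N\fP=[H:k]\log p^2$.
\end{proof}

For $T=0$ we use the theorem of Maillot and R\"ossler on abelian schemes with multiplication by an abelian number field \cite{MR}. We need it for the field $k\subset\Q(\mu_{|\Delta|})$ and the characters $\eta^l$.

\begin{theorem}[Maillot--R\"ossler]\label{MRthm}
Let $S$ be a regular flat projective $R$-scheme. Let $\pi\colon A'\to S$ be a polarized abelian scheme with an action of $o_k$ on which the Rosati involution is conjugation. Give $\mathcal H=\pi_*\Omega_{A'/S}\oplus R^1\pi_*\cO_{A'}$ its $L^2$-metric, and let $\mathcal H^{1,0}$ be the first summand. Then for all $l\ge1$ we have, in $\hCH{}^l(S)$,
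\[
\hch_l(\mathcal H^+)+(-1)^l\,\hch_l(\mathcal H^-)=-a\Big(\kappa_l\big(\ch_{l-1}(\mathcal H^{1,0,+})+(-1)^l\ch_{l-1}(\mathcal H^{1,0,-})\big)\Big).
\]
\end{theorem}

The bundles $\mathcal H^\pm$ have equal rank, and their Chern characters vanish in cohomology in positive degree. So the left side is unchanged if the metric is multiplied by a constant.

\begin{theorem}\label{volume}
We have $\hdeg\hc_n(\cN)\equiv\delta\cdot\mathsf A\pmod\LL$.
\end{theorem}
\begin{proof}
Let $\mathfrak c\subset\hCH{}^*(\M)$ be the ideal generated by the pullback of $\hCH{}^1(\Spec R)$. It contains the classes $a(c)$ of constants and the classes $t_\fP$ of fibres. We have $\mathfrak c^2=0$, and $\mathfrak c$ kills all vertical cycles.

\medskip\noindent\emph{Step 1: reduction to bundles of ranks $1$ and $n-1$.}
The bundles $\cN$ and $\cK$ are modules over the order $\mathfrak O=(O_D\otimes R)^-$ in $M_n(H)$. This order is maximal away from $d$ and is an Iwahori order at each $\fP\mid d$. So every $\mathfrak O$-lattice is projective. Fix an $\mathfrak O$-lattice $\Lambda\subset H^n$ and put
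\[
\cL=\Hom_{\mathfrak O}(\Lambda,\cN),\qquad\cF=\Hom_{\mathfrak O}(\Lambda,\cK).
\]
At each complex place, give $\C^n$ a Hermitian norm whose adjoint involution is $*$. Then $\cN=\C^n\otimes\cL$ and $\cK=\C^n\otimes\cF$ isometrically, for unique metrics on $\cL$ and $\cF$. The bundle $\cL$ extends the one on $\mathrm{Sh}$. Put $\ell=\hc_1(\cL)$ and $h=\hch(\cL\oplus\cF)$.

Filter the left module $\mathfrak O$ with graded pieces $\Lambda_1,\dots,\Lambda_n$ that are lattices in $H^n$. This filters $\cN=\Hom_{\mathfrak O}(\mathfrak O,\cN)$, and likewise $\cK$. At a complex place the filtration comes from a constant flag in $\C^n$. It therefore splits holomorphically and orthogonally, and no Bott--Chern classes appear.

At $\fP\mid d$, the idempotents $e_i$ of $\Z_{p^n}\otimes\cO$ give $\mathfrak O_\fP=\bigoplus_i\mathfrak O_\fP e_i$. These summands represent each of the $n$ homothety classes of lattices exactly once. We may number them so that $\Lambda_\fP\simeq\mathfrak O_\fP e_0$.

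Consequently, the $j$-th graded piece of $(\cN,\cK)$ is obtained from $(\cL,\cF)$ in two moves. First, at each $\fP\mid d$, apply the modification of Corollary \ref{localcor} with an index $i_\fP(j)$. Then tensor with a Hermitian line bundle on $\Spec R$, of class $\varepsilon_j$. For each $\fP$, the map $j\mapsto i_\fP(j)$ is a bijection onto $\{0,\dots,n-1\}$.

Put $\varepsilon=\sum_j\varepsilon_j$ and $\mathbf t=\sum_{\fP\mid d}t_\fP$. Vertical cycles above different primes have product zero, so Corollary \ref{localcor} gives
\begin{align}
\hch(\cN\oplus\cK)&=(n+\varepsilon)\,h+\tbinom n2\,\mathbf t,\label{g1}\\
\hc_n(\cN)&=\ell^n+\varepsilon\,\ell^{n-1}-\sum_{\fP\mid d}\Big(\sum_{l=1}^{n-1}\frac1{p^l-1}\Big)t_\fP\,\ell^{n-1},\label{g2}
\end{align}
where $p$ is the residue characteristic of $\fP$.

\medskip\noindent\emph{Step 2: the Chern character of $\cN\oplus\cK$.}
Let $A'$ be $E$ or a representative of $A$. Scale the metric so that the polarization identifies $\mathcal H^+$ isometrically with $(\mathcal H^-)^\vee=(\Fil A'\oplus\Lie A')^-$. Under this identification $\mathcal H^{1,0,+}=(\Fil A')^-$, while $\mathcal H^{1,0,-}$ is dual to $(\Lie A')^-$. Theorem \ref{MRthm} becomes
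\[
2\,\hch_l\big((\Fil A'\oplus\Lie A')^-\big)=a\Big(\kappa_l\big(\ch_{l-1}(\Lie A')^--\ch_{l-1}(\Fil A')^-\big)\Big).
\]
For $A'=E$ this gives $\hc_1(\Fil E)=-a(\kappa_1)/2$. For $A'=A$ and $l=1$, the right side is $(2n-n^2)\,a(\kappa_1)$. For $l\ge2$ it is $2n\,a(\kappa_l)\,\ell^{l-1}/(l-1)!$, because the de Rham bundle is flat. Twisting by $(\Fil E)^{-1}$, we obtain
\[
\hch(\cN\oplus\cK)=n^2+n\sum_{l\ge1}a(\kappa_l)\,\frac{\ell^{l-1}}{(l-1)!}.
\]

\medskip\noindent\emph{Step 3: conclusion.}
Comparing with \eqref{g1} and using $\mathfrak c^2=0$, we find
\[
h=n-\varepsilon-\frac{n-1}2\,\mathbf t+\sum_{l\ge1}a(\kappa_l)\,\frac{\ell^{l-1}}{(l-1)!}.
\]
The components $h_l$ of positive degree lie in $\mathfrak c$. So Newton's identities reduce to $\hc_l(\cL\oplus\cF)=(-1)^{l-1}(l-1)!\,h_l$. Since $\cF$ has rank $n-1$, we have $0=\hc_n(\cF)=\sum_{l=0}^n\hc_l(\cL\oplus\cF)(-\ell)^{n-l}$. That is,
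\[
\ell^n=\sum_{l=1}^n(l-1)!\,h_l\,\ell^{n-l}=\Big(a\big(\textstyle\sum_{l=1}^n\kappa_l\big)-\varepsilon-\dfrac{n-1}2\,\mathbf t\Big)\,\ell^{n-1}.
\]
Substituting in \eqref{g2} gives
\[
\hc_n(\cN)=\Big(a\big(\textstyle\sum_{l=1}^n\kappa_l\big)-\displaystyle\frac12\sum_{\fP\mid d}\ \sum_{l=1}^{n-1}\frac{p^l+1}{p^l-1}\ t_\fP\Big)\,\ell^{n-1}.
\]
With our normalization of the degree, $\hdeg\big(a(c)\ell^{n-1}\big)=c\,\delta$ and $\sum_{\fP\mid p}\hdeg\big(t_\fP\ell^{n-1}\big)=2\delta\log p$. The theorem follows.
\end{proof}

\subsection{Fourier coefficients of the Eisenstein series}\label{eis}
With $\Phi=\otimes_{p\le\infty}\Phi_p$, define
\[
\cE(\tau,s)=\det(v)^{-n/2}\sum_{g\in P(\Q)\backslash G(\Q)}\Phi(g\,g_\tau,s).
\]
This series has weight $n$ for a congruence subgroup of $G(\Q)$. It continues meromorphically in $s$, and it is holomorphic on the unitary axis $\mathrm{Re}(s)=0$; see \cite{MW}.

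Since $D$ is a division algebra, $P(\Q)\backslash G(\Q)$ is represented by $1$ and the elements $w\mathbf n(b)$. So $\cE(\tau,s)=\sum_T\cE_T(\tau,s)$, with
\begin{align}
\cE_T(\tau,s)&=W_{T,\infty}(\tau,s)\prod_pW_{T,p}(s)\qquad(T\neq0),\label{ET}\\
\cE_0(\tau,s)&=\varphi(0)\det(v)^s+W_{0,\infty}(\tau,s)\prod_pW_{0,p}(s).\label{E0}
\end{align}

\begin{theorem}\label{analytic}
We have $\cE(\tau,0)=0$. The quantity $b_T=-\frac\delta2\,\cE'_T(\tau,0)\,q^{-T}$ is given as follows.
\begin{enumerate}
\item[(i)] If $\Diff(T)=\{p\}$ for a prime $p\nmid N$, then $b_T=\mathrm O^p(T)\cdot\Int_p(T)\cdot\log p^2$.
\item[(ii)] If $\Diff(T)=\{\infty\}$ and $T=Q(x)$ with $x\in V$, then $b_T=\mathrm O^\infty(T)\int_\ball\xi(v^{1/2}x)$.
\item[(iii)] If $\Diff(T)=\{p\}$ with $p\mid N$, then $b_T$ is a constant in $\overline\Q\cdot\log p$.
\item[(iv)] For all other $T\ne0$, we have $b_T=0$.
\item[(v)] $b_0$ differs from $\varphi(0)\,\delta\,\big(\mathsf A-\log\det(4\pi e^\gamma v)\big)$ by a constant in $\LL$.
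\end{enumerate}
\end{theorem}
\begin{proof}
Let $T\ne0$. By \eqref{unram}, the product of the unramified factors in \eqref{ET} is holomorphic at $s=0$. The remaining factors are entire, and those indexed by $\Diff(T)$ vanish at $s=0$. So $\cE_T(\tau,0)=0$.

The zero is at least double if $\Diff(T)$ has two or more elements. The same holds if $T$ has two or more negative eigenvalues. By the Hasse principle, this proves (iv).

Now let $\Diff(T)=\{p\}$ with $p$ finite. The factors at the other places are given by Lemma \ref{lsw} and \eqref{archvalue}. With \eqref{weil}, we obtain
\[
\cE'_T(\tau,0)=(-1)^n\vol(U(n))\vol(K)\cdot\frac{W'_{T,p}(0)}{\epsilon_p\vol(K_p)}\cdot\mathrm O^p(T)\,q^T .
\]
Lemma \ref{degree} then gives $b_T=\mathrm O^p(T)\,W'_{T,p}(0)/\big(\epsilon_p\vol(K_p)\big)$. So (i) follows from Theorem \ref{known}(i), and (iii) follows from Lemma \ref{lsw}. In case (ii), the same argument gives
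\[
b_T\,q^T=\mathrm O^\infty(T)\,\frac{W'_{T,\infty}(\tau,0)}{\epsilon_\infty\vol(U(n))},
\]
and we apply Theorem \ref{known}(ii).

By \eqref{E0} and Proposition \ref{zeroterm},
\[
\cE_0(\tau,s)=\varphi(0)\det(v)^s+c(s)\det(v)^{-s},
\]
where $c(s)$ is a constant multiple of $c_0(s)\prod_{p\mid N}r_p(s)$. Hence $\cE(\tau,0)=\varphi(0)+c(0)$ does not depend on $\tau$. A constant of weight $n$ is zero. So $\cE(\tau,0)=0$ and $c(0)=-\varphi(0)$.

Statement (v) is linear in each $\varphi_p$ with $p\mid N$. Each such $\varphi_p$ is a difference of two functions that do not vanish at $0$, so we may assume that $\varphi(0)\neq0$. Then $\prod_{p\mid N}r_p$ is holomorphic and non-zero at $s=0$. Each $r_p$ is a Laurent series in $s\log p$ with algebraic coefficients. So the logarithmic derivative of the product at $0$ lies in $\LL$. Therefore
\[
\cE'_0(\tau,0)=\varphi(0)\Big(2\log\det v-\frac{c'(0)}{c(0)}\Big),\qquad\frac{c'(0)}{c(0)}\equiv\frac{c_0'(0)}{c_0(0)}\pmod\LL,
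\]
and (v) follows from Corollary \ref{logder}.
\end{proof}

\begin{corollary}
The Main Theorem holds.
\end{corollary}
\begin{proof}
For $T\ne0$, compare Theorem \ref{geom} with parts (i)--(iv) of Theorem \ref{analytic}. The two sides are equal, except when $\Diff(T)=\{p\}$ with $p\mid N$. In that case the degree is zero and $e_T=b_T\in\overline\Q\cdot\log p$.

The formula for $\hdeg\hc_n(\cN)$ is Theorem \ref{volume}. Substituting it in Definition \ref{degdef} and comparing with Theorem \ref{analytic}(v) settles the case $T=0$.
\end{proof}

\end{document}
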